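\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{claim}[prop]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{setup}[prop]{Setup}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Or}{\mathrm{Or}}

\title{The spectrum of simplicial volume\\ of aspherical $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the simplicial volumes of closed aspherical $4$-manifolds are exactly the non-negative right-computable numbers. In particular, they have no gap at zero and include all non-negative rationals. In dimension~$4$, this answers the question of Heuer and L\"oh whether their no-gap theorem holds for aspherical manifolds. The proof controls the bounded cohomology of a group by attaching finitely many cells of dimension at most~$2$. The resulting complexes are realised by $4$-manifolds whose boundary is a graph manifold.
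\end{abstract}

\section{Introduction}

For an orientable closed connected (occ) manifold~$M$, the simplicial volume~$\|M\|$ is the infimum of the $l^1$-norms of its real fundamental cycles~\cite{Gro}. It depends only on the image of the fundamental class in the homology of~$\pi_1(M)$, and so it is of particular interest when $M$ is aspherical.

In dimensions $2$ and~$3$, positive simplicial volumes are bounded away from zero. Heuer and L\"oh showed that there is no such gap in higher dimensions, and that all non-negative rationals occur in dimension~$4$~\cite[Theorems~A and~B]{HL}. Transcendental values~\cite{HL2} and irrational algebraic values~\cite{FL} were found afterwards. On the other hand, every simplicial volume~$r$ is \emph{right-computable}: the set of rationals larger than~$r$ is recursively enumerable~\cite{HL2}.

These examples come from Thom realisation and surgery, which give no control on higher homotopy groups. Heuer and L\"oh asked whether the gap remains absent under asphericity or curvature conditions~\cite[Section~8.4]{HL}. For non-positively curved $4$-manifolds there is a gap: they satisfy $\|M\|\geq|\chi(M)|/11$ by work of Kim and Wan~\cite{KW}, and according to a recent preprint $\chi(M)=0$ forces $\|M\|=0$~\cite{NPC}. For general aspherical manifolds, the difficulty is that the usual constructions, such as the reflection group trick, change simplicial volume in a way that is hard to control; see~\cite{LMR}.

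We show that asphericity imposes no restriction at all in dimension~$4$.

\begin{theorem}[aspherical spectrum; Section~\ref{sec:rc}]\label{thm:A}
A real number is the simplicial volume of an aspherical occ smooth $4$-manifold if and only if it is non-negative and right-computable.

Hence every simplicial volume of an occ $4$-manifold is attained by an aspherical one. These values include all non-negative rationals and are dense in~$\R_{\geq0}$.
\end{theorem}

\subsection*{Method}

As in~\cite{HL}, the values come from $l^1$-semi-norms of $2$-classes. Thom realisation is replaced by the following result.

\begin{theorem}[aspherical realisation; Section~\ref{sec:volume}]\label{thm:B}
Let $\Lambda_0$ be a finitely presented group and let $\alpha\in H_2(\Lambda_0;\R)$ be an integral class. Then there is an aspherical occ smooth $4$-manifold~$M$ with
\[ \|M\|=24\cdot\|\alpha\|_1 .\]
\end{theorem}

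The main tool is a finite $2$-complex that removes unwanted bounded cohomology and preserves asphericity.

\begin{theorem}[Section~\ref{subsec:proofC}]\label{thm:C}
Let $\Lambda$ be a finitely presented group, let $\Gamma$ be a finite rose, and let $\pi_1(\Gamma)\to\Lambda$ be a homomorphism. There are a finite connected $2$-complex $U\supset\Gamma$ and an extension $\pi_1(U)\to\Lambda$ with the following properties.
\begin{enumerate}
\item For every aspherical complex~$Y$ and every map $\Gamma\to Y$, the space $Y\cup_\Gamma U$ is aspherical and contains $Y$ $\pi_1$-injectively.
\item If $\pi_1(U)\to\Lambda$ factors through a group~$G$, then every class in $H^n_b(G;\R)$, $n\geq1$, agrees on the image of~$\pi_1(\Gamma)$ with a class pulled back from~$\Lambda$.
\end{enumerate}
\end{theorem}

We glue the rose~$\Gamma$ back onto a generating set of the whole construction. This produces an ascending HNN extension with the bounded cohomology of $\Lambda=\pi_1(\Sigma)\times\Lambda_0$, where $\Sigma$ is the surface of genus~$2$. We carry out this gluing in a compact $4$-manifold~$N$ whose boundary consists of $\pi_1$-injective circle bundles. Doubling $N$ twice gives~$M$.

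Together with~\cite[Theorem~D]{HL}, Theorem~\ref{thm:B} already yields all rational values. The remaining ones are provided by:

\begin{theorem}[Section~\ref{sec:rc}]\label{thm:D}
Every non-negative right-computable number is the $l^1$-semi-norm of an integral $2$-class of a finitely presented group.
\end{theorem}

Several ingredients are borrowed. The idea of a convex splitting comes from the recent proof that non-abelian free groups have non-trivial bounded cohomology in all degrees at least~$2$~\cite{Spl}. Finiteness of~$U$ rests on Sapir's aspherical Higman embedding~\cite{Sap}. Ascending HNN extensions were used to make bounded cohomology vanish by Fournier-Facio, L\"oh, and Moraschini~\cite{FLM}. The closest precursor of Theorem~\ref{thm:D} is Heuer's description of stable commutator length on recursively presented groups~\cite{Heu}. Encoding right-computable numbers as frequencies in subshifts is familiar from Hochman and Meyerovitch~\cite{HM}.

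\subsection*{Organisation of this article}

Section~\ref{sec:bc} contains the tools from bounded cohomology. Theorem~\ref{thm:C} is proved in Section~\ref{sec:adm}. The manifolds are constructed in Section~\ref{sec:mfd}, and their simplicial volume is computed in Section~\ref{sec:volume}. Section~\ref{sec:rc} proves Theorems~\ref{thm:D} and~\ref{thm:A} and closes with related problems.

\section{Bounded cohomology}\label{sec:bc}

All coefficients are real. For a group~$G$, we equip $C_n(G):=\R[G^{n+1}]$ with the $l^1$-norm. Bounded cochains on~$G$ are invariant bounded functions on~$G^{n+1}$. An invariant bounded cocycle on a non-empty $G$-set defines a class in~$H_b^*(G)$ by pull-back along any orbit map.

\subsection{Known results}

We freely use the duality between the $l^1$-semi-norm and bounded cohomology, and the isometric identification of the bounded cohomology of a connected complex with that of its fundamental group~\cite{Gro,Fri}. In addition, we need the following.

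\begin{prop}\label{prop:known}\hfill
\begin{enumerate}
\item Epimorphisms with amenable kernel preserve the $l^1$-semi-norm on homology~\cite{Gro}.
\item If $\Sigma$ is the closed oriented surface of genus~$2$ and $\alpha\in H_2(G)$, then $\|[\Sigma]\times\alpha\|_1=6\cdot\|\alpha\|_1$~\cite[Theorem~E]{HL}.
\item Every countable group embeds into a countable group~$A$ with $H_b^n(A)=0$ for all $n\geq1$~\cite{BDH,Loe}. For such~$A$, each projection $\Lambda\times A\to\Lambda$ induces an isomorphism in bounded cohomology~\cite{MR}.
\item If $G$ is an ascending HNN extension of~$G_0$, then the restriction $H_b^*(G)\to H_b^*(G_0)$ is injective~\cite{MP}.
\item There is a constant~$K$ such that every null-homologous singular $2$-cycle~$z$ on the torus bounds a chain of norm at most $K\cdot|z|_1$~\cite{MM}.
\end{enumerate}
\end{prop}

The next lemma is the barycentre construction of~\cite{BBFIPP}.

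\begin{lemma}[extension over trees]\label{lem:tree}
Let $G$ be the fundamental group of a finite graph of groups. For each vertex group~$G_v$, let $c_v$ be an alternating $G_v$-invariant $2$-cocycle of norm at most~$1$ on the set of edges at~$v$ in the Bass--Serre tree. Then some class in~$H^2_b(G)$ of norm at most~$1$ restricts to~$[c_v]$ on every~$G_v$.

In particular, if $\alpha_i\in H_2(G_i)$, then $\|\alpha_0+\alpha_1\|_1=\|\alpha_0\|_1+\|\alpha_1\|_1$ in $H_2(G_0*G_1)$.
\end{lemma}
\begin{proof}
Translate the~$c_v$ to all vertices of the tree. Given three edges, evaluate each~$c_v$ on the directions from~$v$ to their midpoints, and sum over~$v$. At most one vertex sees three distinct directions. Thus we obtain an invariant cocycle of norm at most~$1$ that extends the~$c_v$. The last statement follows by duality.
\end{proof}

Let a group~$H$ act freely on a set, and let $\Delta_*$ be the chain complex spanned by an invariant set of tuples that is closed under taking faces. A \emph{model} of a homomorphism $\kappa\colon H\to G$ is a $\kappa$-equivariant augmentation-preserving chain map $\Delta_*\to C_*(G)$ of norm at most $(n+1)!$ in degree~$n$. Every equivariant map from the set to~$G$ induces a model.

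\begin{lemma}\label{lem:model}
There are universal constants~$K_n$ with the following property. If $k$ and~$k'$ are models of conjugate homomorphisms and $e$ is a bounded $n$-cocycle on~$G$, then $e\circ k-e\circ k'=\delta\eta$ for an $H$-invariant cochain~$\eta$ with $\|\eta\|_\infty\leq K_n\cdot\|e\|_\infty$.
\end{lemma}
\begin{proof}
After translating~$k'$, the two homomorphisms agree. Define an equivariant chain homotopy inductively on orbit representatives by coning. The cone operator of~$C_*(G)$ has norm~$1$, so the norm of the homotopy is bounded in terms of the degree.
\end{proof}

\subsection{Convex splittings}

We need a form of the splitting from~\cite{Spl} that is compatible with subgroups, and include a proof.

\begin{prop}\label{prop:split}
Let $\pi\colon B\to Q$ be an epimorphism. For all subgroups $H\leq Q$ there are cochain maps $\sigma^*\colon C_b^*(\pi^{-1}(H))\to C_b^*(H)$ of norm at most~$1$ that commute with restrictions and satisfy $\sigma^*\pi^*=\mathrm{id}$. In particular, $\pi^*\colon H_b^*(Q)\to H^*_b(B)$ is an isometric injection.
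\end{prop}
\begin{proof}
Let $\mathcal S_g$ be the weak-$*$ compact convex set of means on~$\pi^{-1}(g)$. The convolution $(\mu\nu)(f):=\iint f(xy)\,d\nu(y)\,d\mu(x)$ is associative, affine in each variable, and continuous in~$\mu$.

Choose a minimal non-empty closed convex left ideal $I$ of~$\mathcal S_1$. For $m\in I$, the set $\{s\in I\mid sm=s\}$ is a closed convex left ideal. It is non-empty by the Markov--Kakutani theorem, so it equals~$I$. Fix $p\in I$. Then $pkp=p$ for all $k\in\mathcal S_1$.

Let $x\in\pi^{-1}(g)$. The conjugate $p':=x^{-1}px$ has the same property as~$p$, whence
\[ p'kp=p'k(pp'p)=(p'kpp')p=p'p \qquad (k\in\mathcal S_1).\]
Since $p(xk)p=xp'kp$, the mean $\sigma(g):=psp$ does not depend on $s\in\mathcal S_g$. Therefore $\sigma(g)\sigma(h)=\sigma(gh)$. In inhomogeneous notation, the formula
\[ \sigma^*f(g_1|\dots|g_n):=\int\!\cdots\!\int f(x_1|\dots|x_n)\,d\sigma(g_n)(x_n)\cdots d\sigma(g_1)(x_1) \]
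now defines cochain maps with the stated properties.
\end{proof}

\section{Admissible complexes}\label{sec:adm}

Let $\Lambda$ be a finitely presented group. A \emph{labelling} of a complex assigns elements of~$\Lambda$ to its oriented edges, with trivial product around each $2$-cell. It determines a homomorphism from the fundamental group to~$\Lambda$. We fix a finite labelled rose~$\Gamma$ and write $F:=\pi_1(\Gamma)$.

\begin{defn}
A connected complex $W\supset\Gamma$ is \emph{admissible} if for every aspherical complex~$Y$ and every map $\Gamma\to Y$, the space $Y\cup_\Gamma W$ is aspherical and contains $Y$ $\pi_1$-injectively.
\end{defn}

A graph of aspherical spaces with $\pi_1$-injective attaching maps is aspherical, and its vertex spaces are $\pi_1$-injective~\cite{SW}. Since $W\to W/\Gamma$ factors through every $Y\cup_\Gamma W$, we obtain:

\begin{lemma}\label{lem:adm}
Let $W$ be admissible and let $W'$ be a connected graph of spaces with $W$ as a vertex space. Suppose that all other vertex and edge spaces are aspherical, that all attaching maps are $\pi_1$-injective, and that those to~$W$ remain $\pi_1$-injective in~$W/\Gamma$. Then $W'$ is admissible.
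\end{lemma}

\subsection{Approximating homomorphisms by embeddings}

We first make a homomorphism from a free group look like a prescribed embedding, as far as bounded cocycles on small simplices can tell.

\begin{setup}\label{set:datum}
A \emph{datum} consists of a finitely generated free group~$B$, a finitely generated subgroup $C\leq B$ with a chosen basis, an integer $L\geq1$, and homomorphisms $\varphi\colon C\to F$ and $B\to\Lambda$ that induce the same homomorphism $C\to\Lambda$. Let $\Delta_*$ be spanned by the tuples in~$C$ of diameter at most~$L$ in the word metric.
\end{setup}

\begin{prop}\label{prop:local}
An algorithm constructs from each datum a finite admissible labelled $2$-complex~$W$ with the following property. For every bounded $n$-cocycle~$e$ on~$\pi_1(W)$, there are a bounded cocycle~$e_B$ on~$B$ and a $C$-invariant cochain~$\eta$ on~$\Delta_*$ with
\[ \varphi^*e-e_B=\delta\eta\ \text{ on }\Delta_n,\qquad \|e_B\|_\infty\leq\|e\|_\infty,\qquad\|\eta\|_\infty\leq K'_n\cdot\|e\|_\infty. \]
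The constant $K_n'$ depends only on~$n$.
\end{prop}

\begin{proof}
\emph{Step 1: A group with torsion.}
Choose a finite index subgroup $C_1\leq C$ whose Schreier graph~$\Theta$ has girth greater than~$20L$. Let $d$ be the distance between midpoints of edges of~$\Theta$. Introduce generators~$s_v$ for the vertices and $t_\epsilon$ for the edges. For an edge~$\epsilon$ from $v$ to~$w$ that corresponds to the basis element~$x$, put $y_\epsilon:=s_v^{-1}\varphi(x)s_w$. Define
\[ P:=\bigl\langle F,s_v,t_\epsilon\bigm| t_\epsilon^2,\ \ [t_\epsilon,t_{\epsilon'}]\text{ if }d(\epsilon,\epsilon')\leq2L,\ \ [t_\epsilon,y_{\epsilon'}]\text{ if }d(\epsilon,\epsilon')\leq L\bigr\rangle. \]
Multiplying the elements~$y_\epsilon$, respectively $y_\epsilon t_\epsilon$, along paths from the base vertex gives maps $y,\psi\colon C\to P$. They restrict to homomorphisms on~$C_1$ and are equivariant for these. On~$C_1$, the homomorphism $y$ is conjugate to~$\varphi$.

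The homomorphism $\psi|_{C_1}$ is injective, even after killing $F$ and the~$s_v$. Indeed, this quotient is a right-angled Coxeter group. If a non-empty word is trivial in it, then some letter~$t_\epsilon$ occurs twice and commutes with all letters in between. For the word of a reduced path this is impossible, because the edges within distance~$2L$ of~$\epsilon$ form a tree.

Number the edges, and let $P_j$ be defined like~$P$, but using only the first~$j$ of the~$t_\epsilon$. If $\epsilon$ is the next edge, then
\[ P_{j+1}=P_j*_{H_j}(H_j\times\Z/2). \]
Here $H_j$ is generated by the~$y_{\epsilon'}$ with $d(\epsilon,\epsilon')\leq L$ and the earlier~$t_{\epsilon'}$ with $d(\epsilon,\epsilon')\leq2L$. Let $P'_j$ be the kernel of the homomorphism $P_j\to(\Z/2)^j$ that kills $F$ and the~$s_v$, and define $P'\leq P$ in the same way.

\begin{claim}\label{claim:free}
The group $H_j$ injects into $P_j/\langle\!\langle F\rangle\!\rangle$, and $H_j\cap P_j'$ is free of finite rank.
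\end{claim}

Let $\widehat H$ be the abstract group on the listed generators of~$H_j$, subject to those relations of~$P$ that involve only these symbols. This is a graph product of cyclic groups. Define $\widehat H^+$ likewise, allowing all~$y_{\epsilon'}$ with $d(\epsilon,\epsilon')\leq3L$. It retracts onto~$\widehat H$.

We define $P_j\to\widehat H^+$ as follows. Kill~$F$ and all~$t_{\epsilon'}$ that are not generators of~$\widehat H^+$. The edges within distance~$3L$ of~$\epsilon$ form a tree, so the images of the~$s_v$ can be chosen such that $y_{\epsilon'}\mapsto y_{\epsilon'}$ on this tree. All relations are respected, because a surviving~$t_{\epsilon'}$ is only required to commute with elements~$y_{\epsilon''}$ from the tree. Hence $\widehat H\cong H_j$, and the first assertion follows.

Now add the generators~$t_{\epsilon'}$ of~$\widehat H$ in order of increasing distance from~$\epsilon$, and then the~$y_{\epsilon'}$. Each new generator is required to commute only with a set of pairwise commuting involutions among the previous ones. For the~$t_{\epsilon'}$ this is the four-point condition in a tree; for the~$y_{\epsilon'}$ it is the triangle inequality. So $H_j$ is built from finite groups by amalgams and HNN extensions over finite groups, and all these finite groups inject into~$(\Z/2)^j$. Inductively, the kernel is free. This proves Claim~\ref{claim:free}.

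\smallskip
\emph{Step 2: The complex.}
Let $X_0$ be the wedge of~$\Gamma$ with a rose on the~$s_v$. The group $P'_{j+1}$ is a graph of groups with two vertex groups~$P_j'$ and finitely many edge groups, which are conjugates of $H_j\cap P_j'$. We can therefore join two copies of~$X_j$ by cylinders over finite roses to obtain a finite $2$-complex~$X_{j+1}$ with fundamental group~$P'_{j+1}$. The complex $X_j$ contains $2^j$ disjoint copies of~$\Gamma$. Up to conjugation in~$P_j'$, they represent exactly the $P_j$-conjugates of the inclusion of~$F$.

In the last complex~$X_j$, identify all these copies of~$\Gamma$ with each other. Let $C_2:=C_1\cap\psi^{-1}(P')$. For each $p$ in a set of representatives of $P'\backslash P$, attach a rose for~$B$ by a cylinder that realises the inclusion $C_2\to B$ at one end and $p\psi p^{-1}\colon C_2\to P'$ at the other. This is~$W$.

The complex $W$ is obtained from a rose containing~$\Gamma$ by attaching cylinders in rounds. Collapse each copy of~$\Gamma$ in~$X_j$ to its own point. The resulting complex~$\overline X_j$ has fundamental group $P_j'/\langle\!\langle F\rangle\!\rangle$, with the normal closure taken in~$P_j$. After round~$j$, our complex modulo~$\Gamma$ consists of copies of~$\overline X_j$ with finitely many points identified, so each copy is $\pi_1$-injective. By Claim~\ref{claim:free} and the injectivity of~$\psi$ modulo~$F$, Lemma~\ref{lem:adm} applies in every round. Thus $W$ is admissible.

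Extend $F\to\Lambda$ to~$P$ by killing the $s_v$ and~$t_\epsilon$. Each identification above matches two homomorphisms to~$\Lambda$ that are conjugate. Hence $W$ has a labelling extending that of~$\Gamma$. All steps are effective: presentations of finite index subgroups come from the Reidemeister--Schreier method, and a basis of a group known to be free is found by searching through Tietze transformations.

\smallskip
\emph{Step 3: Comparing $y$ and~$\psi$.}
For a tuple $\rho=(c_0,\dots,c_k)$ of diameter at most~$L$, let $A_\rho\leq P$ be generated by the~$t_\epsilon$ for the edges in the image in~$\Theta$ of its convex hull. This group is finite and commutes with the~$y_\epsilon$ for these edges. Let $\mu_\rho\in\R[P]$ be the uniform distribution on $\psi(c_0)A_\rho$. Subdivide barycentrically and send a flag $\rho_0\subset\dots\subset\rho_n$ of faces to
\[ \mu_{\rho_0}\otimes\dots\otimes\mu_{\rho_n}\in C_n(P). \]
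This defines a model of $\psi|_{C_1}$. The same recipe, with distributions~$\mu'_\rho$ on $y(c_0)A_\rho$, gives a model of~$y|_{C_1}$. If $\rho_0=(c)$ and $c'$ is a vertex of~$\rho_i$, then $\psi(c)^{-1}\psi(c')\in y(c)^{-1}y(c')A_{\rho_i}$. Therefore
\[ \psi(c)^{-1}\mu_{\rho_i}=y(c)^{-1}\mu'_{\rho_i}\quad\text{for all }i. \]
So every invariant cochain on~$P$ has the same pull-back under the two models.

\smallskip
\emph{Step 4: The cocycle on~$B$.}
Write $e'$ for the pull-back of~$e$ to~$P'$, and $e_B$ for the average of its restrictions to the copies of~$B$. Choose a $P'$-equivariant map $r\colon P\to P'$. Let $\bar e(g_0,\dots,g_n)$ be the average of $e'(r(pg_0),\dots,r(pg_n))$ over $p\in P'\backslash P$. This is a bounded cocycle on~$P$.

Denote the pull-back along a model of a homomorphism~$\kappa$ on~$C_2$ by~$\kappa^!$. Write $\approx$ for equality up to the coboundary of a $C_2$-invariant cochain whose norm is at most~$\|e\|_\infty$ times a constant depending on~$n$. For $\kappa\colon C_2\to P'$, Lemma~\ref{lem:model} gives $\kappa^!\bar e\approx\operatorname{avg}_p(p\kappa p^{-1})^!e'$. All $P$-conjugates of the inclusion of~$F$ become conjugate in~$\pi_1(W)$. Consequently
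\[ \varphi^*e\approx\varphi^!\bar e\approx y^!\bar e\approx\psi^!\bar e\approx\operatorname{avg}_p(p\psi p^{-1})^!e'\approx e_B \]
on~$\Delta_*$. Both ends are $C$-invariant, so averaging the primitive over $C_2\backslash C$ finishes the proof.
\end{proof}

\subsection{From infinite to finite complexes}

We use Sapir's embedding theorem. Here a presentation is called aspherical if its presentation complex is.

\begin{thm}[\cite{Sap}]\label{thm:sapir}
Every finitely generated group with a recursive aspherical presentation embeds into a group with a finite aspherical presentation.
\end{thm}

The following consequence keeps track of labels and of admissibility.

\begin{prop}\label{prop:finite}
Let $W$ be the union along~$\Gamma$ of a computable sequence of finite admissible labelled $2$-complexes. Then there are a finite admissible labelled $2$-complex~$U$ and a homomorphism $\pi_1(W)\to\pi_1(U)$ that is compatible with the maps from~$F$ and to~$\Lambda$.
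\end{prop}
\begin{proof}
Attaching the complexes one at a time shows that $W$ is admissible. Since $\Lambda$ is finitely presented, there is a finite generating set such that every trivial word in it bounds a triangulated disk labelled in this set. After a computable subdivision, all $2$-cells of~$W$ are thus triangles and only finitely many labels occur.

Colour each cell by its dimension and the labels of its sides. Colour each cell of the barycentric subdivision~$W'$ by the colour of the smallest old cell containing it, together with its position in that cell. There are finitely many colours, and we can label~$W'$ so that labels depend only on colours.

The edges of a given colour form a disjoint union of stars. For a colour~$c$ of triangles, let $Z_c$ be the union of these triangles and of all edges that have the colour of one of their sides. The components of~$Z_c$ are contractible: they are stars of half-edges at an old vertex, with triangles attached along one side, each triangle having its own apex.

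Attach a new copy of~$\Gamma$ to the old one by a cylinder; from now on, $\Gamma$ means the new copy. Then identify all vertices of~$W'$ of the same colour, and call the result~$W_1$. Up to homotopy we have only wedged on circles, so $W_1$ is admissible.

If $Z\subset W'$ has contractible components, then its image~$\overline Z$ in~$W_1$ is homotopy equivalent to a graph. Moreover, $\overline Z$ is $\pi_1$-injective in~$W_1/\Gamma$. To see this, map $\pi_1(W_1/\Gamma)$ to the free group on the vertices of~$W'$ by sending an edge from $v$ to~$w$ to~$v^{-1}w$. A non-trivial loop in~$\overline Z$ is homotopic to a concatenation of paths in~$Z$ from $v_i$ to~$w_i$, where $v_i\neq w_i\neq v_{i+1}$. Its image is a non-empty reduced word.

In~$W_1$, the edges $\epsilon_0,\epsilon_1,\dots$ of one colour have the same endpoints and the same label. Replace them by a single edge~$\epsilon$ with this label and two loops $a,b$ with trivial label at its initial vertex. Re-attach the $2$-cells using the $\pi_1$-injective map $\epsilon_k\mapsto b^kab^{-k}\epsilon$. Doing this for every colour gives a labelled complex~$W_2$ with finite $1$-skeleton. It is admissible by Lemma~\ref{lem:adm}.

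Let $D_c\subset W_2$ consist of the $2$-cells of colour~$c$ and the three finite graphs that replace their sides. Up to homotopy, it is obtained from~$\overline Z_c$ by three of the amalgamations that turn $W_1$ into~$W_2$, with the same edge spaces. So $D_c$ is aspherical, and it is $\pi_1$-injective in~$W_2/\Gamma$ by the normal form theorem. All loops in~$D_c$ have trivial label.

By Theorem~\ref{thm:sapir}, there is a $\pi_1$-injective cellular map from~$D_c$ to a finite aspherical $2$-complex. Attach the mapping cylinders of these maps to~$W_2$. The labelling extends, and the result is admissible by Lemma~\ref{lem:adm}. Each $2$-cell of~$D_c$ is now a free face of a $3$-cell. Collapsing all these pairs leaves the required finite $2$-complex~$U$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}\label{subsec:proofC}

The data in Setup~\ref{set:datum} can be enumerated, because $\Lambda$ is finitely presented. Apply Proposition~\ref{prop:local} to all of them, and then Proposition~\ref{prop:finite}. The resulting complex~$U$ has the first property.

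Let $h\colon\pi_1(U)\to G$ and $\ell\colon G\to\Lambda$ be a factorisation, put $G_0:=h(F)$, and let $e$ be a bounded $n$-cocycle on~$G$. Choose $A\geq G_0$ as in Proposition~\ref{prop:known}(3), and embed $G_0$ into $\Lambda\times A$ by $g\mapsto(\ell(g),g)$. Let $\pi\colon B\to\Lambda\times A$ be an epimorphism from a countable free group. The group $C:=\pi^{-1}(G_0)$ is free, so $\pi|_C=h\circ\varphi$ for some $\varphi\colon C\to F$.

Exhaust $C$ and~$B$ by finitely generated subgroups $C^{(k)}\leq B^{(k)}$. Choose integers~$L_k$ so large that every finite subset of~$C$ eventually has diameter at most~$L_k$ in~$C^{(k)}$. Together with $\varphi$ and the first component of~$\pi$, these are data. The cochains from Proposition~\ref{prop:local} are uniformly bounded. Their pointwise limits along a non-principal ultrafilter are a bounded cocycle~$e_B$ on~$B$ and a bounded cochain~$\eta$ on~$C$ with
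\[ \pi^*(e|_{G_0})-e_B|_C=\delta\eta. \]
Applying $\sigma^*$ from Proposition~\ref{prop:split} shows that $[e]|_{G_0}$ is the restriction of $[\sigma^*e_B]\in H^n_b(\Lambda\times A)$. The latter class is pulled back from~$\Lambda$. \qed

\section{Manufacturing aspherical $4$-manifolds}\label{sec:mfd}

Let $\Lambda_0$ and $\alpha$ be as in Theorem~\ref{thm:B}, and put $\Lambda:=\pi_1(\Sigma)\times\Lambda_0$. We will attach handles to a product $S\times R$ of two surfaces with boundary. The generators of a presentation will correspond to handles and the relators to round handles.

\subsection{Letters and relators}\label{subsec:letters}

Let $\Gamma$ have three petals $p_1,p_2,p_3$ with trivial label, and further petals, called \emph{label petals}, whose labels form a symmetric generating set of~$\Lambda$ containing~$1$. Let $U$ be given by Theorem~\ref{thm:C}. We may assume that $U$ is a presentation complex in which
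\begin{itemize}
\item every relator has length~$3$ and involves three distinct generators, and
\item every generator outside~$\Gamma$ is non-trivial in $\pi_1(U/\Gamma)$.
\end{itemize}
Indeed, collapse a maximal tree and substitute $x'^{-1}x''$ for each generator~$x$ outside~$\Gamma$. Then replace each relator $z_1\cdots z_k$, where we may take $k\geq2$, by the relators $d_{j-1}z_jd_j^{-1}$ with new generators~$d_j$, $j\in\Z/k$. Up to homotopy this only wedges on circles, so Theorem~\ref{thm:C} still holds. The homomorphism to~$\Z$ with $\Gamma\mapsto0$, $x',x''\mapsto1$, and $d_0\mapsto2$ is non-zero on all new generators.

The \emph{horizontal letters} are the generators of~$U$ and one more symbol~$b$. The \emph{vertical letters} are $\tau,\tau_0,\dots,\tau_5$. The letter~$b$ and the vertical letters get the trivial label.

Represent $\alpha$ by a closed connected oriented surface. Remove two disks for each letter~$x$ to obtain~$R$, with a homomorphism $\pi_1(R)\to\Lambda_0$. View $R$ as a central disk with bands; these give a basis~$\cQ$ of~$\pi_1(R)$. On the two boundary circles belonging to~$x$, choose intervals $x^+$ and~$x^-$ that lie on the central disk. For each band~$q$ there is a simple arc from $\tau^+$ to~$\tau_0^+$ that passes once through~$q$ and through no other band. We orient $q$ in this direction.

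Let $\gamma_1,\dots,\gamma_5$ be further symbols, which will denote generators of~$\pi_1(S)$. The first four are labelled by the generators of~$\pi_1(\Sigma)$ that come from a decomposition of the punctured surface into a disk and four bands. The label of~$\gamma_5$ is trivial. Let $g_1,\dots,g_m$ list each horizontal letter twice, and each $q\in\cQ$ and each~$\gamma_i$ once. Put $g_0:=1$. Choose positive words~$u_j$ of equal length in the label petals such that $u_j$ has the label of~$g_j$, and set
\[ v_j:=p_1^{\,j}p_2^{\,m-j},\qquad w_j:=u_jv_jp_3v_j\qquad(0\leq j\leq m). \]
We use the following relators, in this order:
\begin{itemize}
\item[(R1)] the relators of~$U$;
\item[(R2)] $\tau_i=\tau w_0$ for $0\leq i\leq5$;
\item[(R3)] $g_j\tau_{i(j)}=\tau w_j$ for $1\leq j\leq m$, where $i(j)=i$ if $g_j=\gamma_i$, and $i(j)=0$ otherwise.
\end{itemize}

Draw each relator as a cycle with one oriented edge for each occurrence of a letter; the symbols $q$ and~$\gamma_i$ contribute no edge. We call the vertices \emph{corners}. The corners of (R1) and those along the words~$w_j$, including the endpoints, are \emph{upper}. The others are \emph{lower}. Choose a \emph{base corner} in each relator, taking the initial point of~$w_j$ in (R2) and (R3). Join each base corner to that of the next relator by a $b$-edge, and call the resulting graph~$\Omega$.

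The $x$-edges of~$\Omega$ define a bijection $I_x^+\to I_x^-$ from their initial to their terminal corners, and $|I_x^\pm|\geq2$. Order the corners as follows: upper corners precede lower ones; within each kind, follow the order of the relators; within a relator, follow the direction of $w_j$ or~$g_j$, and use any order in (R1). The words~$w_j$ are positive and no letter is repeated in a relator (R1). Hence all the bijections $I^+_x\to I_x^-$ preserve the order.

\subsection{The manifold $N$}

Let $S$ be a disk with the following bands, in this order along its boundary: the four bands $\gamma_1,\dots,\gamma_4$, and then one band~$a_c$ with adjacent feet for each corner~$c$. All bands are oriented from their first foot to their second. The band~$a_c$ encloses a boundary circle, the \emph{hole}~$c$, on which we mark a point of the central disk. We set $\gamma_5:=a_c$ for the first base corner~$c$. Capping all boundary circles gives~$\Sigma$, and thus a homomorphism $\pi_1(S)\to\pi_1(\Sigma)$.

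For a letter~$x$, let $S^\pm_x\subset S$ be a regular neighbourhood of the holes in~$I_x^\pm$ and of the radii to their marked points. This is a planar surface with fundamental group $\langle a_c\mid c\in I_x^\pm\rangle$. As the order is preserved, there is an orientation-preserving diffeomorphism $S_x^+\to S_x^-$ that induces $I_x^+\to I_x^-$ and maps radii to radii.

We make one exception. For $1\leq i\leq5$, the set $I^+_{\tau_i}$ consists of a corner~$c$ from (R2) and a later corner~$c'$ from (R3). In the definition of $S^+_{\tau_i}$, replace the two radii by the simple arc that runs from~$c$ to the second foot of~$\gamma_i$, backwards through this band, and on to~$c'$.

Starting from $S\times R$, attach for each letter~$x$ a \emph{handle} $S_x^+\times[0,1]^2$ that joins $S^+_x\times x^+$ to $S_x^-\times x^-$. Use the diffeomorphism above and respect orientations. The products of the holes with~$R$ are thereby joined into a part $S^1\times B_0$ of the boundary. The surface $B_0$ consists of a copy~$R_c$ of~$R$ for each corner and a band for each edge of~$\Omega$. The band of an $x$-edge represents the path~$x$, except that the band at the exceptional corner~$c'$ represents~$\gamma_i\tau_i$.

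Each relator is thus spelled by a simple closed curve in~$B_0$. This curve follows the bands of its cycle and crosses each~$R_c$ inside the central disk; if $g_j=q$, it instead uses the chosen arc through~$q$ in the lower corner. These curves are disjoint. Along each of them attach a \emph{round handle}, that is, the product of~$S^1$ with a $3$-dimensional $2$-handle.

We obtain a compact oriented smooth $4$-manifold~$N$. Let $G:=\pi_1(N)$. The labels define an epimorphism $\ell\colon G\to\Lambda$ that kills all~$a_c$.

The boundary of~$N$ is divided along tori into \emph{faces}, each of which is the product of a circle, the \emph{fibre}, with a compact surface whose fundamental group is non-abelian and free:
\begin{itemize}
\item[(F1)] the complement of $S_x^\pm$ in~$S$, with fibre the boundary circle $t_x^\pm$ of~$R$ containing~$x^\pm$; and $S_x^+$, with fibre the band sum $t_x^+\cdot xt_x^-x^{-1}$;
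\item[(F2)] the pair of pants bounded by these three circles, with fibre the boundary curve of~$S_x^+$ that is not a hole;
\item[(F3)] the surface~$R$, with fibre the boundary curve of~$S$ that is not a hole;
\item[(F4)] the surface~$B_1$ obtained from~$B_0$ by surgery on the relator curves, with fibre a hole.
\end{itemize}
The surface $B_1$ is connected, because the relator curve crosses each~$R_c$ in an arc between distinct boundary circles. Let $\partial_0N$ be the union of the faces (F1), and $\partial_1N$ the union of the others. Each torus lies between a face in~$\partial_0N$ and a face in~$\partial_1N$, and their two fibres form a basis of its fundamental group. All fibres lie in the kernel of~$\ell$.

\subsection{Asphericity}

\begin{prop}\label{prop:N}
The manifold $N$ is aspherical and all its faces are $\pi_1$-injective.
\end{prop}

\begin{proof}
\emph{A $2$-complex for~$N$.}
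Up to homotopy, $S\times R$ is a product of two roses. The handle of~$x$ adds an edge~$x$ and one square for each $x$-edge of~$\Omega$, which conjugates the corresponding generators~$a_c$. A round handle adds the $2$-cell of its relator and a $3$-cell. This $3$-cell runs exactly once over each square of the cycle, and we collapse it through one of them. In (R2) and (R3), we take the square of the $\tau_i$-edge. Thus $N$ is homotopy equivalent to a $2$-complex~$K$ containing the product of the two roses.

For a relator~$r$, write $a_r$ for the generator at its base corner. The remaining squares of~$r$ express each of its corner generators as $a_c=h_c^{-1}a_rh_c$, where $h_c$ is the word from the base corner to~$c$. In (R2) and (R3), the word $h_c$ is a prefix of~$w_j$, or~$\tau^{-1}$, or $\tau^{-1}g_j$ with $g_j$ a horizontal letter. After eliminating these generators, we have the relators (R1)--(R3) and
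\[ [a_r,h_cqh_c^{-1}],\qquad[\gamma_i,q]\quad(i\leq4),\qquad b^{-1}a_rb=a_{r'}, \]
where $c$ is a corner of~$r$, $q\in\cQ$, and $r'$ is the successor of~$r$.

\smallskip
\emph{The infinite cyclic cover.}
Map the vertical letters to $1\in\Z$ and all other generators to~$0$. The corresponding cover of the presentation complex has vertex set~$\Z$. The \emph{level} of a cell is its largest vertex. Let $K[k,n]$ consist of the loops at the vertex~$k$ and all cells of levels $k+1,\dots,n$. We call a family of group elements \emph{independent} if it freely generates a free group. We prove by induction on~$n\geq k$:
\begin{itemize}
\item $K[k,n]$ is aspherical and, if $n>k$, contains $K[k,n-1]$ $\pi_1$-injectively;
\item for every horizontal letter~$x$, the family $\cQ\cup x\cQ x^{-1}$ at level~$n$ is independent.
\end{itemize}
This is clear for $n=k$. For the inductive step, let $G^-:=\pi_1(K[k,n-1])$ and collapse the new edge~$\tau$. A superscript minus sign marks generators at level~$n-1$. We add level~$n$ in four stages.

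\emph{Stage 1: $\Gamma$, the $\tau_i$, (R2), and (R3).} The relators (R2) eliminate the~$\tau_i$. Then (R3) reads $g_j^-w_0=w_j$, or equivalently
\[ p_3\,(v_jv_0^{-1})\,p_3^{-1}=v_j^{-1}u_j^{-1}g_j^-u_0v_0\qquad(1\leq j\leq m). \]
The elements $v_jv_0^{-1}=p_1^{\,j}p_2^{-j}$ are independent. So are the right-hand sides: after killing $G^-$ and the label petals they become $p_2^{-m}(p_2^{\,j}p_1^{-j})p_2^{\,m}$. This stage therefore adds free generators and forms an HNN extension over a free group. Call the new group~$G'$. The~$w_j$ have equal length, so there is a homomorphism $G'\to\Z$ that kills~$G^-$ and sends every petal to~$1$. Hence the petals are non-trivial, and the prefixes of each~$w_j$ lie in distinct cosets~$G^-h$.

\emph{Stage 2: the rest of~$U$.} By Theorem~\ref{thm:C}(1), the complex remains aspherical, and its fundamental group~$G''$ contains~$G'$. All generators of~$U$ are non-trivial in~$G''$; for those outside~$\Gamma$, use the quotient $\pi_1(U/\Gamma)$. As a relator (R1) has length~$3$, its three elements~$h_c$ are distinct.

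\emph{Stage 3: $\cQ$, $\gamma_1,\dots,\gamma_4$, and the~$a_r$.} First form the free product $G''*F(\cQ)$. Normal forms show the following: if $H\leq G''$ and the cosets $Hh_1,Hh_2,\dots$ in~$G''$ are distinct, then $H$ and the groups $h_iF(\cQ)h_i^{-1}$ generate their free product. The lower corners of a relator contribute nothing, or $\cQ^-$, or $\cQ^-\cup g_j^-\cQ^-(g_j^-)^{-1}$. These families are independent in~$G^-$ by induction. By Stages 1 and~2, for each relator~$r$ the family
\[ E_r:=(h_cqh_c^{-1})_{c\in r,\;q\in\cQ} \]
is therefore independent. So $a_r$ and $\gamma_i$ are stable letters of HNN extensions over the free groups $\langle E_r\rangle$ and $F(\cQ)$, respectively.

\emph{Stage 4: the letter~$b$.} The~$a_r$ are independent, as one sees by killing all other generators. So $b$ is also the stable letter of an HNN extension over a free group.

Each stage preserves asphericity and is $\pi_1$-injective. Killing the new $a_r$ and~$\gamma_i$ defines a retraction
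\[ \pi_1(K[k,n])\longrightarrow G''*F(\cQ)*\langle b\rangle. \]
In the target, $\cQ\cup x\cQ x^{-1}$ is independent for every horizontal letter~$x$. This completes the induction.

The cover is the increasing union of the $K[k,n]$. Thus $N$ is aspherical and $G$ is torsion-free. Moreover, the following statements hold in all sufficiently large $K[k,n]$, and hence in~$G$:
\begin{itemize}
\item[(a)] For every letter~$x$, the family $\cQ\cup x\cQ x^{-1}$ is independent. For vertical~$x$ this follows from Stage~3.
\item[(b)] If $r_0,r_1,\dots$ are the relators, then $\bigcup_ib^iE_{r_i}b^{-i}$ is independent. This follows from the retraction.
\end{itemize}

\smallskip
\emph{The group $\pi_1(S)$ injects into~$G$.}
Let $w$ be in the kernel. For each band~$a$ of~$S$, let $\xi_a\in\Z G$ be the Fox derivative $\partial w/\partial a$. In the universal cover of~$K$, the cycle $\sum_a\xi_a\cdot a$ bounds a $2$-chain~$D$. For every $q\in\cQ$,
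\[ \partial\sum_a\xi_a\cdot(a\times q)=(1-q)\sum_a\xi_a\cdot a=\partial\bigl((1-q)D\bigr). \]
By asphericity, $\sum_a\xi_a\cdot(a\times q)=(1-q)D$. Take $q'\neq q$, and let $\zeta$ be the coefficient of $a\times q'$ in~$D$. The equations for $q$ and~$q'$ give $(1-q)\zeta=0$ and $\xi_a=(1-q')\zeta$. Since $q$ has infinite order, $\zeta=0$, and so all~$\xi_a$ vanish. By Magnus' theorem, $w$ lies in the commutator subgroup of the kernel. The kernel is thus perfect and free, hence trivial.

\smallskip
\emph{The faces.}
We now know that the base surfaces of (F1)--(F3) are $\pi_1$-injective, using (a) for (F2) and (F3), and that all fibres are non-trivial in~$G$.

For (F4), consider the $3$-manifold $B_0\times[0,1]$ with the $2$-handles attached. Dually, it is $B_1\times[0,1]$ with $1$-handles attached, so it contains $B_1$ $\pi_1$-injectively. Its fundamental group is the free product of the~$\pi_1(R_c)$, which injects into~$G$ by~(b).

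Finally, a non-abelian free group has trivial centre and $G$ is torsion-free. So in each case the product of the base surface and the fibre is $\pi_1$-injective as well.
\end{proof}

\subsection{Doubling twice}

Let $N'$ be the double of~$N$ along~$\partial_0N$, and let $M$ be the double of~$N'$ along its boundary. This is an occ smooth $4$-manifold.

\begin{prop}\label{prop:M}
The manifold $M$ is aspherical.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:N}, the manifold $N'$ is aspherical, and it suffices to show that $\partial N'$ is $\pi_1$-injective. Its components are the doubles of the faces $Y\subset\partial_1N$. Let $\widetilde Y$ be a component of the preimage of~$Y$ in the universal cover of~$N$. By normal forms in graphs of groups, we have to check that distinct boundary planes of~$\widetilde Y$ lie in distinct lifts of faces in~$\partial_0N$.

Suppose that two of them lie in the same lift. The fibre~$t$ of that lift stabilises both planes, and so belongs to the stabiliser $\pi_1(Y)$ of~$\widetilde Y$. The base surface of~$Y$ is hyperbolic, so the only elements stabilising two boundary planes are the powers of the fibre of~$Y$. This is impossible, because the two fibres generate a group isomorphic to~$\Z^2$.
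\end{proof}

\section{The simplicial volume of $M$: Proof of Theorem~\ref{thm:B}}\label{sec:volume}

\subsection{The bounded cohomology of $N$}

\begin{prop}\label{prop:iso}
The map $\ell^*\colon H_b^n(\Lambda)\to H_b^n(G)$ is an isometric isomorphism for all $n\geq 1$.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:split}, only surjectivity needs proof. Let $G_0\leq G$ be generated by the petals of~$\Gamma$. The relators (R2) and (R3) give
\[ \tau_i=\tau w_0,\qquad \tau^{-1}g_j\tau=w_jw_0^{-1}\in G_0. \]
All the $a_r$ are conjugates of~$\gamma_5$ by powers of~$b$. Hence $G$ is generated by $G_0$ and~$\tau$. The petals occur among the~$g_j$, so $\tau^{-1}G_0\tau\leq G_0$. There is also a homomorphism $G\to\Z$ that kills~$G_0$ and sends $\tau$ to~$1$. Therefore $G$ is an ascending HNN extension of~$G_0$.

By (R1), the homomorphism $\pi_1(U)\to\Lambda$ factors through~$\ell$. By Theorem~\ref{thm:C}(2), every class on~$G$ agrees on~$G_0$ with a class pulled back from~$\Lambda$. By Proposition~\ref{prop:known}(4), the two classes are equal.
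\end{proof}

Attach $D^2\times B$ to each face $S^1\times B$ of~$N$, and then a ball $D^2\times D^2$ for each torus. We call these pieces \emph{caps} and the resulting closed manifold~$\widehat N$. Since $\ell$ kills the fibres, it defines a map
\[ f=(f_1,f_2)\colon\widehat N\longrightarrow\Sigma\times B\Lambda_0. \]

\begin{lemma}\label{lem:class}
The class $\beta:=f_*[\widehat N]$ equals $[\Sigma]\times\alpha$.
\end{lemma}
\begin{proof}
The same capping can be performed at each stage of the construction of~$N$. For $S\times R$ it yields a product of closed surfaces representing $[\Sigma]\times\alpha$.

Attaching the handle of~$x$ changes the capped manifold as follows. We remove two balls, namely the products of the surfaces $S_x^\pm$, with their holes filled, and the disks bounded by~$t_x^\pm$. We insert the handle and the new caps along it. The removed and the inserted pieces form a closed manifold. Its fundamental group is generated by fibres, which bound disks in it, so it is simply connected. For a round handle, we remove $D^2\times S^1\times[0,1]$ and insert the round handle with two balls; these pieces form~$S^4$. In both cases the class in the aspherical space $\Sigma\times B\Lambda_0$ is unchanged.
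\end{proof}

By Proposition~\ref{prop:known}(2), we have $\|\beta\|_1=6\cdot\|\alpha\|_1$.

\subsection{The upper bound}

Let $\varepsilon>0$. We first construct a relative fundamental cycle~$c'$ of the union of the caps such that $|c'|_1+|\partial c'|_1<\varepsilon$ and each simplex of~$\partial c'$ lies in a face.

The disk has relative fundamental cycles of arbitrarily small norm. On each $D^2\times B$, take the product of such a cycle with a fixed relative fundamental cycle of~$B$. At each torus, the two adjacent caps induce small cycles that represent opposite fundamental classes. Their sum bounds a small chain in the torus by Proposition~\ref{prop:known}(5). Together with the chains on the two solid tori, this gives a small cycle in $\partial(D^2\times D^2)$, which we fill by a cone. The sum of the products and the cones is~$c'$.

Choose a chain~$c$ in~$N$ such that $c+c'$ is a fundamental cycle of~$\widehat N$. For every $5$-chain~$d$ in~$N$, the alternating sum of the four copies of $c+\partial d$ is a fundamental cycle of~$M$, because the simplices in the faces cancel in pairs. By the Hahn--Banach theorem,
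\[ \|M\|\leq4\cdot\inf_d|c+\partial d|_1=4\cdot e(c) \]
for some singular cocycle~$e$ on~$N$ with $\|e\|_\infty\leq1$.

By Proposition~\ref{prop:iso} and the open mapping theorem, we can write $e=f^*e_\Lambda+\delta\eta$. Here the cocycle $e_\Lambda$ and the cochain $\eta$ are bounded by a constant~$C$ that depends only on~$N$. The class of~$e_\Lambda$ has semi-norm at most~$1$, since $\ell^*$ is isometric. Thus
\[ e(c)=\langle[e_\Lambda],\beta\rangle-e_\Lambda(f_*c')-\eta(\partial c')\leq\|\beta\|_1+C\cdot\varepsilon. \]
Letting $\varepsilon\to0$ gives $\|M\|\leq24\cdot\|\alpha\|_1$.

\subsection{The lower bound}

Let $Z_i$ be the union of the caps of the faces in~$\partial_iN$ and the balls at the tori. The map~$f_1$ is trivial on the fundamental group of each component of~$Z_1$, and the same holds for $f_2$ and~$Z_0$. We may therefore assume that $f_1(Z_1)$ and $f_2(Z_0)$ are the base points.

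Write $M$ as the union of four copies~$N_{ij}$ of~$N$, where $N_{0j}$ meets~$N_{1j}$ along~$\partial_1N$ and $N_{i0}$ meets~$N_{i1}$ along~$\partial_0N$. Let $\iota$ be a based orientation-reversing homeomorphism of~$\Sigma$, and let $\kappa_0,\kappa_1$ be the inclusions of the summands of $B\Lambda_0\vee B\Lambda_0$. The maps $(\iota^if_1,\kappa_jf_2)$ on the~$N_{ij}$ fit together to give a map
\[ M\longrightarrow\Sigma\times(B\Lambda_0\vee B\Lambda_0). \]
In the alternating sum of the four corresponding maps on~$\widehat N$, the contributions of the caps cancel. So $[M]$ is sent to
\[ \sum_{i,j}(-1)^{i+j}(\iota^i\times\kappa_j)_*\beta=2\cdot[\Sigma]\times(\kappa_{0*}\alpha-\kappa_{1*}\alpha). \]
By Proposition~\ref{prop:known}(2) and Lemma~\ref{lem:tree}, this class has semi-norm $24\cdot\|\alpha\|_1$. Together with Proposition~\ref{prop:M} and the upper bound, this proves Theorem~\ref{thm:B}. \qed

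\section{Right-computable values: Proofs of Theorems~\ref{thm:D} and~\ref{thm:A}}\label{sec:rc}

\subsection{A recursively presented group}

Let $T$ be Thompson's group acting on the circle, and let $\Or$ be the orientation cocycle. The group $T$ is finitely presented and simple~\cite{CFP}. The space $H^2_b(T)$ is spanned by~$[\Or]$, which is $-2$ times the Euler class and is non-zero in~$H^2(T)$~\cite[Sections~3.6 and~5.2]{HL}. Its semi-norm is~$1$: the rotation number on the Euler extension has defect~$1$~\cite[Theorem~5.2]{HL}, so the Euler class has semi-norm at least~$1/2$~\cite[Lemma~2.58]{Cal}. By duality, there are integral classes $\alpha_0\in H_2(T)$ for which
\[ \|\alpha_0\|_1=\langle[\Or],\alpha_0\rangle=:k \]
is an arbitrarily large integer.

Let $r\geq0$ be right-computable. Choose $\alpha_0$ with $k>r$, and write $\theta:=r/k$ as the infimum of a computable sequence of fractions $p_n/q_n$. Let $X\subset\{0,1\}^\Z$ consist of the sequences that, for all~$n$, have at most $p_n$ ones in each interval of length~$q_n$. Let $t$ be the shift and $O:=\{x\in X\mid x_0=1\}$. The sequences
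\[ x_i=\lfloor s+(i+1)\theta\rfloor-\lfloor s+i\theta\rfloor, \]
with $s$ uniformly distributed in~$[0,1)$, define an invariant probability measure~$\mu$ on~$X$ with $\mu(O)=\theta$.

Write $C(X,T)$ for the group of locally constant maps, and put $\cG:=C(X,T)\rtimes\langle t\rangle$. A clopen set $W\subset X$ defines a homomorphism $i_W\colon T\to\cG$, which sends $g$ to the map with value~$g$ on~$W$ and value~$1$ elsewhere. The class $\alpha_W:=i_{W*}\alpha_0$ is invariant under shifting~$W$. It is additive under disjoint unions by the K\"unneth formula, since $H_1(T)=0$.

The sum of the characteristic functions of $O,tO,\dots,t^{q_n-1}O$ is at most~$p_n$. It is therefore a sum of $p_n$ characteristic functions of clopen sets. Hence $q_n\|\alpha_O\|_1\leq p_nk$ for all~$n$, and
\begin{equation}\label{eq:upper}
\|\alpha_O\|_1\leq r.
\end{equation}

The subgroup generated by $t$, $i_X(T)$, and $i_O(T)$ has recursively enumerable word problem. Indeed, a word with $t$-exponent sum zero defines an explicit locally constant map on~$\{0,1\}^\Z$. By compactness, the cylinder sets that miss~$X$ can be enumerated.

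\subsection{Proof of Theorem~\ref{thm:D}}

Choose three dyadic arcs $J_1,J_2,J_3$ whose interiors cover the circle, such that no two of them cover it. Let $F_i\leq T$ be the copy of Thompson's group~$F$ supported in~$J_i$. It is finitely generated. Its commutator subgroup~$F_i'$ is perfect and consists of the elements that are trivial near the endpoints~\cite{CFP}. The group generated by the~$F_i'$ can move every proper closed arc into the interior of~$J_1$. So it contains all elements of~$T$ that fix an arc pointwise, and it equals~$T$ by simplicity.

Define finitely generated subgroups of~$\cG$ by
\[ E_i:=\langle t,\,i_X(F_i),\,i_O(F_i)\rangle,\qquad V_{ij}:=\langle E_i,E_j\rangle. \]
Commutators of elements of $i_W(F_i')$ and $i_{W'}(F_i')$ generate $i_{W\cap W'}(F_i')$. Hence $E_i$ contains $C(X,F_i')$.

Take $V_{12}*V_{13}*V_{23}$ and identify the two copies of each~$E_i$. In this group, $i_X$ and~$i_O$ define two homomorphisms from $F_1*F_2*F_3$. Kill the images of $\ker(F_1*F_2*F_3\to T)$ under both, and call the quotient~$\cG'$. Since the $E_i$ are finitely generated and $T$ is finitely presented, we have imposed only finitely many relations. There is a natural homomorphism $\cG'\to\cG$, so the~$V_{ij}$ inject into~$\cG'$. Moreover, $i_O$ lifts to $j_O\colon T\to\cG'$.

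\begin{claim}\label{claim:rc}
We have $\|j_{O*}\alpha_0\|_1\leq r$ in $H_2(\cG')$.
\end{claim}
\begin{proof}
Let $P:=F_1'*F_2'*F_3'$. Each clopen set~$W$ gives a homomorphism $j_W\colon P\to\cG'$. For disjoint $W$ and~$W'$, the images commute and $j_{W\cup W'}=j_W\cdot j_{W'}$. This can be checked on pairs of generators, which lie in a common~$V_{ij}$.

Let $L$ be generated by all these images; it is normalised by~$t$. For $g\in\ker(P\to T)$, we have $j_W(g)=j_{X\setminus W}(g)^{-1}$, and so this element is central in~$L$. Every element of~$L$ is a product $\prod_lj_{W_l}(g_l)$ over a partition of~$X$ into non-empty clopen sets. It follows that the kernel of $L\to C(X,T)$ is central. Thus $\langle L,t\rangle\to\cG$ is an epimorphism with abelian kernel. Since $j_O(T)\leq L$, the claim follows from~\eqref{eq:upper} and Proposition~\ref{prop:known}(1).
\end{proof}

By Higman's theorem~\cite{Hig}, each $V_{ij}$ embeds into a finitely presented group~$H_{ij}$. Let $\Lambda_0$ be obtained by amalgamating $\cG'$ with the three groups~$H_{ij}$ over the~$V_{ij}$. It is the quotient of $H_{12}*H_{13}*H_{23}$ by the finitely many relations above, so it is finitely presented. Let $\alpha\in H_2(\Lambda_0)$ be the image of~$j_{O*}\alpha_0$. This class is integral, and $\|\alpha\|_1\leq r$ by Claim~\ref{claim:rc}.

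The group $\cG'$ acts through~$\cG$ on the set of locally constant maps $X\to S^1$. It preserves the alternating cocycle
\[ (\xi_0,\xi_1,\xi_2)\longmapsto\int_X\Or\bigl(\xi_0(x),\xi_1(x),\xi_2(x)\bigr)\,d\mu(x), \]
which has norm at most~$1$. Its class pulls back under~$j_O$ to $\theta\cdot[\Or]$. Each~$V_{ij}$ fixes a constant map with value outside $J_i\cup J_j$. So the cocycle can be pulled back to $\coprod\cG'/V_{ij}$, which is the set of edges at the vertex of~$\cG'$ in the Bass--Serre tree. By Lemma~\ref{lem:tree}, its class extends to~$\Lambda_0$ with norm at most~$1$. Therefore $\|\alpha\|_1\geq\theta k=r$. \qed

\subsection{Proof of Theorem~\ref{thm:A}}

Simplicial volumes of occ manifolds are right-computable~\cite[Theorems~B and~E]{HL2}. Conversely, let $r\geq0$ be right-computable. Theorem~\ref{thm:D} provides an integral $2$-class of semi-norm~$r/24$ in a finitely presented group. Theorem~\ref{thm:B} turns it into an aspherical occ smooth $4$-manifold of simplicial volume~$r$. \qed

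\subsection{Related problems}

Taking products with a fixed closed hyperbolic manifold and using the product estimates~\cite[Proposition~2.9]{HL}, we see that aspherical manifolds also have no gap in dimensions at least~$6$. Our argument does not treat dimension~$5$, and it gives exact values only in dimension~$4$.

The faces of~$N$ have Euler characteristic zero, so
\[ \chi(M)=4\cdot\chi(N)=4\cdot\Bigl(\chi(S)\chi(R)-\sum_x\chi(S_x^+)\Bigr)>0. \]
In particular, for $\alpha=0$ we obtain $\|M\|=0$ and $\chi(M)\neq0$. Thus the implication ``$\|M\|=0\Rightarrow\chi(M)=0$'' proposed by Gromov for aspherical manifolds~\cite[p.~232]{Gro93} fails for these examples, as does the inequality of Kim and Wan.

Our fundamental groups contain products of free groups and depend on Sapir's embedding. It would be interesting to know whether there is a gap for aspherical $4$-manifolds whose fundamental group is hyperbolic, or residually finite.

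\end{document}
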